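\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\V{\mathcal{V}}
\def\C{\mathcal{C}}

\title{Flows with zero entropy and Lebesgue spectrum on every compact manifold of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic problem in smooth ergodic theory is to decide which statistical properties a volume preserving flow can have on a given manifold. Anosov showed that every compact connected manifold of dimension at least three carries an ergodic flow. Hu, Pesin and Talitskaya showed that it carries a Bernoulli flow. Mixing flows of zero entropy have been harder to find, and the known constructions need a manifold of a special kind. We show that no condition on the manifold is necessary, even if one asks for the spectrum of a Bernoulli flow and for almost linear divergence of orbits. More precisely, let $w:[0,\infty)\to(1,\infty)$ be any continuous function with $w(t)/t\to\infty$. Then every compact connected manifold of dimension at least three carries a $C^\infty$ volume preserving flow $(\Phi_t)$ that has countable Lebesgue spectrum and satisfies
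$$\|D\Phi_t\|\leq w(|t|)$$
for all $t\in\R$.
\end{abstract}

\section{Introduction}
Let $M$ be a compact connected $C^\infty$ manifold of dimension $d$. It may have a boundary and it need not be orientable. By a volume on $M$ we mean a probability measure $\mu$ with a smooth positive density. A flow $(\Phi_t)_{t\in\R}$ that preserves $\mu$ acts unitarily, by $f\mapsto f\circ\Phi_t$, on the space $L^2_0(\mu)$ of square integrable functions with mean zero. The flow is ergodic if this action has no non-zero invariant vector, and mixing if
$$\lim_{t\to\infty}\int (f\circ\Phi_t)\,\overline{g}\,d\mu=0$$
for all $f,g\in L^2_0(\mu)$. It has countable Lebesgue spectrum if the action is unitarily equivalent to multiplication by $e^{2\pi i\lambda t}$ on $L^2(\R,d\lambda;\ell^2)$. This is the spectrum of a Bernoulli flow, and it implies mixing by the Riemann--Lebesgue lemma.

The usual source of mixing is the exponential divergence of nearby orbits. To measure divergence we fix a Riemannian metric and write $\|D\Phi_t\|=\sup_{p\in M}\|D_p\Phi_t\|$. If this quantity grows subexponentially then the flow has zero topological entropy. Mixing can also occur in this regime, the classical example being the horocycle flow of a compact hyperbolic surface. That example is tied to the geometry of its phase space, and one would like to know whether this is unavoidable.

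\begin{question}
\label{question}
Which manifolds carry a smooth volume preserving flow that is mixing and has zero entropy? On which of them can such a flow have Lebesgue spectrum?
\end{question}

In dimension two the topology matters. Kochergin \cite{Koc} constructed mixing flows on the orientable surfaces of positive genus, whereas the Poincar\'e--Bendixson theorem rules out even ergodic flows on the sphere. In higher dimensions there is no obstruction if either mixing or zero entropy is given up. Anosov \cite{Ano} constructed an ergodic flow on every $M$ with $d\geq3$, using the approximation by conjugation method of \cite{AK}. Hu, Pesin and Talitskaya \cite{HPT} constructed a Bernoulli flow on every such $M$, and these flows have positive entropy.

Less is known when both properties are required. The standard form of the method of \cite{AK} produces systems that return close to the identity along a sequence of times, and so cannot mix. Fayad \cite{Fay} found mixing time changes of linear flows on $\T^d$ for $d\geq 3$. Fayad and Katok \cite{FK} combined the two techniques and obtained mixing examples on other manifolds, but as they point out in \cite[Section 2.4]{FK}, their construction needs an action of $\T^3$. They also pose the analogue of Question \ref{question} for diffeomorphisms of the disc \cite[Section 3.1]{FK}, which we do not address here. On the second part of Question \ref{question}, the closest results are the following.

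\begin{thm}
\label{known}
Lebesgue spectrum occurs for the following flows of zero entropy.
\begin{itemize}
\item \cite{Par,FU,FFK} The horocycle flow of a compact hyperbolic surface and its smooth time changes have countable Lebesgue spectrum.
\item \cite[Theorem 1]{FFK} There is an area preserving flow on $\T^2$ with one fixed point that has countable Lebesgue spectrum.
\item \cite[Theorem 1]{AFK} There is an analytic time change of a minimal linear flow on $\T^5$ that has countable Lebesgue spectrum.
\end{itemize}
\end{thm}

In discrete time, a recent preprint \cite{OAI} constructs a diffeomorphism of $\T^3$ with simple Lebesgue spectrum. All of these examples live on homogeneous spaces with infinite fundamental group. In this paper we answer both parts of Question \ref{question} in every dimension $d\geq 3$: there is no restriction on the manifold. We also obtain a bound on the divergence of orbits that is far stronger than zero entropy.

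\begin{thm}
\label{Main theorem}
Let $M$ be a compact connected manifold of dimension $d\geq3$ with a volume $\mu$. Let $w:[0,\infty)\to(1,\infty)$ be a continuous function such that $w(t)/t\to\infty$ as $t\to\infty$. Then there is a $C^\infty$ flow on $M$ that preserves $\mu$, has countable Lebesgue spectrum, and satisfies $\|D\Phi_t\|\leq w(|t|)$ for all $t\in\R$.
\end{thm}

Taking $w$ to be a polynomial gives a mixing flow of zero topological entropy. Its time one map is a diffeomorphism of zero entropy with countable Lebesgue spectrum. The example of $S^2$ shows that the assumption $d\geq3$ is needed. The flows we construct on a general manifold have fixed points. In Remark \ref{sphere} we show that on $S^3$ these can be avoided, and in Remark \ref{lower} we show that some polynomial growth of $\|D\Phi_t\|$ is necessary.

The scheme of the proof is taken from Baker's construction of iterated function systems with super-exponentially close cylinders \cite{Bak}. There, two parameters take turns at being almost resonant. Each controls the scales at which the other cannot, so that every scale is controlled although no exact resonance is present in the limit. We use families of invariant tori in place of resonances, and time scales in place of spatial scales. An alternation of two Liouville frequencies had been used earlier in dynamics by Yoccoz \cite{Yoc} and Fayad \cite{Fay}, and it also underlies \cite{AFK}.

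Several other ideas are borrowed. Changing coordinates by a map that commutes with a periodic motion is due to Anosov and Katok \cite{AK,Ano}, and the use of Baire's theorem in that setting goes back to \cite{AK,FH}. Working in an open set of full measure, with a system that is flat at its boundary, is a device from \cite{Kat,BFK}. Deducing absolute continuity from a shear of constant sign follows Forni and Ulcigrai \cite{FU}. Obtaining Lebesgue spectrum from a convergent sequence of spectral densities appears in work of de la Rue \cite{dlR} on induced transformations.

\section{Proof of Theorem \ref{Main theorem}}
Throughout this section $M$, $\mu$ and $w$ are fixed. We write $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$.

\subsection{Spectral measures}
Let $\V$ be the space of smooth vector fields on $M$ that are tangent to the boundary and whose flows preserve $\mu$. We fix a complete metric $\operatorname{dist}$ on $\V$ that induces the $C^\infty$ topology. For $X\in\V$ we denote the flow by $\Phi^X_t$, and the orthogonal projection onto the invariant functions by $P_X$. For $f,g\in L^2(\mu)$ the spectral measure $\sigma^X_{f,g}$ is the complex measure on $\R$ determined by
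$$\int (f\circ\Phi^X_t)\,\overline g\,d\mu=\int e(\lambda t)\,d\sigma^X_{f,g}(\lambda).$$
We will use the following standard consequences of the spectral theorem and the mean ergodic theorem, for which we refer to \cite{CFS}.
\begin{itemize}
\item The measure $\sigma^X_{f,g}$ is sesquilinear in $(f,g)$, and its total variation satisfies
\begin{equation}
\label{TV}
|\sigma^X_{f,g}|(\R)\leq\|f\|_2\|g\|_2.
\end{equation}
\item For every $f\in L^2(\mu)$,
\begin{equation}
\label{atom}
\sigma^X_{f,f}(\{0\})^{1/2}=\|P_Xf\|_2=\inf_{T>0}\left\|\frac1T\int_0^Tf\circ\Phi^X_t\,dt\right\|_2.
\end{equation}
\item Suppose that all spectral measures of a closed invariant subspace are absolutely continuous. Then the action on this subspace is determined by a multiplicity function $\mathbf m:\R\to\{0,1,\ldots,\infty\}$, defined almost everywhere and additive under orthogonal sums. Countable Lebesgue spectrum means that $\mathbf m=\infty$ almost everywhere. For any $g_1,\ldots,g_n$ in the subspace and almost every $\lambda$,
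\begin{equation}
\label{rank}
\mathbf m(\lambda)\geq\operatorname{rank}\left(\frac{d\sigma^X_{g_i,g_l}}{d\lambda}(\lambda)\right)_{1\leq i,l\leq n}.
\end{equation}
\end{itemize}

If $X_j\to X$ in $\V$, then $f\circ\Phi^{X_j}_t\to f\circ\Phi^X_t$ in $L^2(\mu)$, uniformly for bounded $t$. This is clear for continuous $f$ and follows for all $f$ by density. Hence $\sigma^{X_j}_{f,g}\to\sigma^X_{f,g}$ weakly. Weak limits do not inherit absolute continuity, so we introduce a finer metric. Let $(f_i)_{i=1}^\infty$ be dense in the unit ball of $L^2_0(\mu)$, let
$$J_n:=\{\lambda\in\R:1/n<|\lambda|<n\},$$
and define
$$\Delta(X,Y):=\operatorname{dist}(X,Y)+\sum_{i,l,n\geq1}2^{-i-l-n}\,\big|\sigma^X_{f_i,f_l}-\sigma^Y_{f_i,f_l}\big|(J_n).$$
By \eqref{TV}, $\Delta(X_j,X)\to0$ if and only if $X_j\to X$ in $\V$ and
\begin{equation}
\label{convergence}
\big|\sigma^{X_j}_{f,g}-\sigma^X_{f,g}\big|(J_n)\to0\quad\text{for all }f,g\in L^2_0(\mu)\text{ and }n\in\N.
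\end{equation}

\begin{lemma}
\label{complete}
The metric space $(\V,\Delta)$ is complete.
\end{lemma}
\begin{proof}
A $\Delta$-Cauchy sequence $(X_j)$ converges in the $C^\infty$ topology to some $X\in\V$. For fixed $i,l,n$, the restrictions of $\sigma^{X_j}_{f_i,f_l}$ to the open set $J_n$ converge in total variation. Testing against continuous functions with compact support in $J_n$ shows that the limit is the restriction of $\sigma^X_{f_i,f_l}$.
\end{proof}

\subsection{Time changes of linear flows}
Let
$$k:=d-2,\qquad Q:=(0,1)^k,\qquad N:=\T^2\times Q.$$
We write points of $N$ as $p=(\theta,z)$ and Lebesgue measure on $N$ as $dp$. We write $\partial$ for $\partial/\partial z_1$, and
$$AF(z):=\int_{\T^2}F(\theta,z)\,d\theta.$$
A vector $\omega\in\R^2$ is regarded as a constant vector field on $N$, and $p+u\omega$ means $(\theta+u\omega,z)$.

Let $\phi:N\to(0,\infty)$ be smooth with $\int\phi\,dp=1$. The flow of the vector field $\omega/\phi$ preserves the measure $\phi\,dp$ and each torus $\T^2\times\{z\}$. At time $t$ it sends $p$ to $p+u\omega$, where $u$ is determined by
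\begin{equation}
\label{time}
t=\tau_\omega(u,p):=\int_0^u\phi(p+v\omega)\,dv.
\end{equation}
Let $\sigma^\omega_{f,g}$ denote the spectral measures of this flow. In the next lemma it is important that no arithmetic condition is placed on $\omega$.

\begin{lemma}
\label{shear}
Suppose that $\partial\phi>0$ on $N$, and let $f,g\in L^2(\phi\,dp)$. Then $\sigma^\omega_{f,g}$ is absolutely continuous on $\R\setminus\{0\}$ for every $\omega\in\R^2$. Moreover, for each $n$ its restriction to $J_n$ depends continuously on $\omega$ in total variation.
\end{lemma}
\begin{proof}
By \eqref{TV} we may assume that $f$ and $g$ are smooth and supported in $\T^2\times K$, where $K\subset Q$ is compact. Put $F=f\phi$ and $G=\overline g\phi$, and let
$$I_\omega(u,\lambda):=\int_NF(p+u\omega)G(p)\,e(-\lambda\tau_\omega(u,p))\,dp.$$
We can write $\tau_\omega(u,p)=uS(p)$, where $S(p)=\int_0^1\phi(p+su\omega)\,ds$. On $\T^2\times K$ we have
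$$\partial S\geq\min_{\T^2\times K}\partial\phi>0,$$
and $\partial S,\partial^2S,\partial^3S$ are bounded there independently of $u$ and $\omega$. The function $a(p)=F(p+u\omega)G(p)$ and its derivatives $\partial a,\partial^2a$ are also bounded independently of $u$ and $\omega$. For $\lambda u\neq0$, two integrations by parts in $z_1$ give
$$I_\omega(u,\lambda)=\frac{1}{(2\pi i\lambda u)^2}\int_N\partial\left(\frac{1}{\partial S}\,\partial\left(\frac{a}{\partial S}\right)\right)e(-\lambda uS)\,dp.$$
Together with the trivial bound, this yields
\begin{equation}
\label{decay}
|I_\omega(u,\lambda)|\leq\frac{C}{1+\lambda^2u^2},
\end{equation}
where $C$ does not depend on $u$, $\lambda$ or $\omega$.

Let $\chi$ be a smooth function with compact support in $\R\setminus\{0\}$, and let $\widehat\chi(t)=\int\chi(\lambda)e(-\lambda t)\,d\lambda$. Write $\Phi_t$ for the flow of $\omega/\phi$. We apply Fourier inversion, and then for each $p$ we substitute $t=\tau_\omega(u,p)$, so that $dt=\phi(p+u\omega)\,du$. This gives
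\begin{align*}
\int\chi\,d\sigma^\omega_{f,g}&=\int_N\int_\R\widehat\chi(t)f(\Phi_tp)G(p)\,dt\,dp\\
&=\int_N\int_\R\widehat\chi(\tau_\omega(u,p))F(p+u\omega)G(p)\,du\,dp\\
&=\int_\R\int_\R\chi(\lambda)I_\omega(u,\lambda)\,d\lambda\,du.
\end{align*}
The first two double integrals converge absolutely because $\widehat\chi$ is integrable, and the last does so by \eqref{decay}. It follows that on $\R\setminus\{0\}$ the measure $\sigma^\omega_{f,g}$ has density $\int_\R I_\omega(u,\lambda)\,du$.

For fixed $(u,\lambda)$ the number $I_\omega(u,\lambda)$ depends continuously on $\omega$. By \eqref{decay} and dominated convergence, $\omega\mapsto I_\omega$ is continuous as a map into $L^1(\R\times J_n)$. This proves the second assertion.
\end{proof}

We call $\omega\in\R^2$ irrational if $m\cdot\omega\neq0$ for all $m\in\Z^2\setminus\{0\}$.

\begin{lemma}
\label{twist}
Suppose that $\phi$ depends only on $z$, that $\partial\phi>0$, and that $\omega$ is irrational. Then the invariant functions in $L^2(\phi\,dp)$ are the functions of $z$, and the flow of $\omega/\phi$ has countable Lebesgue spectrum on their orthogonal complement.
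\end{lemma}
\begin{proof}
The space $L^2(\phi\,dp)$ is the orthogonal sum of the subspaces $e(m\cdot\theta)L^2(Q,\phi\,dz)$, $m\in\Z^2$. On the subspace with index $m$ the flow acts as multiplication by $e(t\lambda_m(z))$, where $\lambda_m=(m\cdot\omega)/\phi$. If $m\neq0$ then $\partial\lambda_m$ never vanishes. So $\lambda_m$ maps $\phi\,dz$ to a measure equivalent to Lebesgue measure on $(m\cdot\omega)J$, where the open interval $J\subseteq(0,\infty)$ is the range of $1/\phi$. The subspace therefore has absolutely continuous spectrum, with multiplicity at least one on $(m\cdot\omega)J$. The numbers $m\cdot\omega$ are dense in $\R$, so every $\lambda\neq0$ belongs to $(m\cdot\omega)J$ for infinitely many $m$.
\end{proof}

\subsection{Our construction}
We first place $N$ inside $M$. We use the following case of a theorem of Greene and Shiohama \cite{GS}: if two smooth positive volume forms on a connected oriented non-compact manifold without boundary have the same finite total mass, then some diffeomorphism takes one to the other.

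\begin{lemma}
\label{model}
There is a diffeomorphism identifying $N$ with an open subset of full measure in the interior of $M$, and a smooth positive function $\phi_0=\phi_0(z_1)$, with the following properties.
\begin{enumerate}
\item On $N$ we have $\mu=\phi_0\,dp$ and $\partial\phi_0>0$.
\item For every $\omega\in\R^2$ the vector field $\omega/\phi_0$ extends to an element $Y_\omega$ of $\V$.
\item There is a constant $C_0$ such that $\|D\Phi_t^{Y_\omega}\|\leq1+C_0|\omega||t|$ for all $\omega$ and $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an auxiliary complete Riemannian metric on the interior of $M$. The complement of the cut locus of a point is open and has full measure. It is diffeomorphic to a star-shaped open subset of $\R^d$, and hence to $\R^d$. Removing a linear subspace of codimension two from $\R^d$, we obtain an open set $U\subset M$ of full measure that is diffeomorphic to $\T\times B$, where $B$ is the open unit ball in $\R^{d-1}$. By the theorem of Greene and Shiohama, we may identify $U$ with $\T\times B$ so that $\mu$ becomes normalised Lebesgue measure.

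For $\theta\in\R^2$, let $R_\theta:U\to U$ translate the first factor by $\theta_1$ and rotate the first two coordinates of $b\in B$ through the angle $2\pi\theta_2$. This is where we need $d\geq3$. These maps preserve $\mu$ and the function $r=|b|^2$. Let $V_\omega$ be the generator of the flow $(R_{t\omega})$.

Let $r_j=1-2^{-j}$ and $U_j=\{r\leq r_j\}$. Each $U_j$ is compact and invariant, and $R_\theta$ is periodic in $\theta$. So there is an increasing sequence of constants $(C_j)_{j\geq1}$ such that
\begin{equation}
\label{Cj}
\|D_pR_\theta\|\leq1+C_j|\theta|\quad\text{and}\quad\|V_\omega(R_\theta p)\|\,\|D_pr\|\leq C_j|\omega|
\end{equation}
for all $p\in U_j$ and $\theta,\omega\in\R^2$. The norms here come from the fixed metric on $M$.

Define $\rho_j(r)=\exp(-1/(r_j-r))$ for $r<r_j$, and $\rho_j(r)=0$ otherwise. The vector field $\rho_j(r)V_\omega$ preserves $\mu$ and has compact support in $U$, so it extends by zero to an element of $\V$. Choose $c_j>0$ decreasing so quickly that:
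\begin{itemize}
\item the series $\rho=\sum_jc_j\rho_j$ converges in $C^\infty([0,1])$;
\item the series $Y_\omega=\sum_jc_j\rho_j(r)V_\omega$ converges in $\V$ for $\omega=(1,0)$ and $\omega=(0,1)$, and hence for all $\omega$;
\item the sum $C_0=\sum_jc_jC_j\sup_{[0,1]}(\rho_j+|\rho_j'|)$ is finite.
\end{itemize}
Multiplying all the $c_j$ by one constant, we may assume that $\int_U\rho(r)\,d\mu=1$. Note that $\rho>0$ and $\rho'<0$ on $[0,1)$.

On $U$ the flow of $Y_\omega$ is $p\mapsto R_{t\rho(r(p))\omega}(p)$. Given $p\in U$, let $i$ be minimal with $p\in U_i$. Then $\rho_j$ and $\rho_j'$ vanish at $r(p)$ for $j<i$, so the chain rule and \eqref{Cj} give
$$\|D_p\Phi^{Y_\omega}_t\|\leq1+C_i|\omega||t|\big(\rho(r(p))+|\rho'(r(p))|\big)\leq1+C_0|\omega||t|.$$
Since $U$ is dense in $M$, this proves the third property.

Finally, take spherical coordinates on the part of $B$ where $(b_1,b_2)\neq(0,0)$. They consist of the angle $\theta_2\in\T$, the radius $|b|$, and $d-3$ further angles in $(0,\pi)$. In these coordinates $\rho(r)\mu$ is the product of Lebesgue measure on $\T^2$ and $k$ probability measures on open intervals, each with a smooth positive density. Let $z_1,\ldots,z_k$ be the distribution functions of these $k$ measures, with $z_1$ corresponding to the radius. The coordinates $(\theta,z)$ identify an open set of full measure with $N$, and in them $\rho(r)\mu=dp$ and $V_\omega=\omega$. The first two properties hold with $\phi_0=1/\rho(r)$.
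\end{proof}

We call $(H,\phi)$ an admissible pair if $H$ is a diffeomorphism of $N$, $\phi$ is a smooth positive function on $N$, and:
\begin{enumerate}
\item $\partial\phi>0$ on $N$;
\item $H$ maps the measure $\phi\,dp$ to $\mu$;
\item outside a compact subset of $N$, the map $H$ is the identity and $\phi=\phi_0$.
\end{enumerate}
For such a pair, the vector field $H_*(\omega/\phi)$ agrees with $Y_\omega$ outside a compact subset of $N$. It therefore extends to an element of $\V$, which we denote by $X(H,\phi,\omega)$. We say that $X\in\V$ is slow if $\|D\Phi^X_t\|<w(|t|)$ for all $t\in\R$.

\begin{lemma}
\label{moving}
Let $(H,\phi)$ be an admissible pair and write $X_\omega=X(H,\phi,\omega)$. Then the spectral measures of each $X_\omega$ are absolutely continuous on $\R\setminus\{0\}$, the map $\omega\mapsto X_\omega$ is continuous from $\R^2$ to $(\V,\Delta)$, and the set of $\omega$ for which $X_\omega$ is slow is open.
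\end{lemma}
\begin{proof}
The map $\omega\mapsto X_\omega$ is linear, so it is continuous in the $C^\infty$ topology. The map $H$ does not depend on $\omega$, and it is a measure preserving conjugacy between the flows of $\omega/\phi$ and $X_\omega$. So the first two assertions follow from Lemma \ref{shear}.

Choose a compact set $K\subset Q$ such that $H$ is the identity and $\phi=\phi_0$ outside $\T^2\times K$. On the open invariant set $M\setminus(\T^2\times K)$ the flows of $X_\omega$ and $Y_\omega$ agree. For $p\in\T^2\times K$, the solution $u=u(t,p)$ of \eqref{time} satisfies
$$|u|\leq\frac{|t|}{\min\phi}\quad\text{and}\quad|\nabla_pu|=\frac{|(\nabla_p\tau_\omega)(u,p)|}{\phi(p+u\omega)}\leq|u|\,\frac{\max|\nabla\phi|}{\min\phi},$$
where the extrema are taken over $\T^2\times K$. This compact set is preserved by $H$. On it $H$ and $H^{-1}$ have bounded derivatives, and the Euclidean metric is comparable to the metric of $M$. Combining these facts with Lemma \ref{model}, we obtain
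$$\|D\Phi^{X_\omega}_t\|\leq C(1+|\omega||t|),$$
where $C$ depends only on $(H,\phi)$.

Now suppose that $X_{\omega_0}$ is slow. Since $w(t)/t\to\infty$, there is a $T$ such that $\|D\Phi^{X_\omega}_t\|<w(|t|)$ whenever $|t|\geq T$ and $|\omega-\omega_0|\leq1$. Both sides of this inequality are continuous in $(\omega,t)$, so it also holds for all $|t|\leq T$ when $\omega$ is close to $\omega_0$.
\end{proof}

The next lemma regroups a family of circles into tori that are almost equidistributed. Rearrangements of this type are standard in the method of \cite{AK}. What we need in addition is that the inequality $\partial\phi>0$ survives. We write $\theta=(x,y)$.

\begin{lemma}
\label{regroup}
Let $\phi=\phi(z)$ be a smooth function with $\partial\phi>0$ that equals $\phi_0$ outside a compact subset of $N$. Let $F\in L^1(dp)$ have integral zero and let $\epsilon>0$. Then there is a diffeomorphism $h$ of $N$ such that:
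\begin{enumerate}
\item $h$ preserves $dp$, commutes with translations in $y$, and is the identity outside a compact set;
\item $\partial(\phi\circ h)>0$ on $N$;
\item $\|A(F\circ h)\|_{L^1(Q)}<\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L\geq5$ be an integer. For $1\leq l\leq L$, choose a smooth function $b_l$ with compact support in $((l-1)/L,l/L)$ such that $0\leq b_l<1$ and $\int b_l=(L-1)/L^2$. We regard these as functions both on $(0,1)$ and on $\T$. Put $b=\sum_lb_l$ and
$$\kappa(x,v):=1-b(x)b(v)+L\sum_{l=1}^Lb_l(x)b_l(v),\qquad(x,v)\in\T\times(0,1).$$
This function is positive, has integral one in each variable separately, and equals one when $v$ is near $0$ or $1$. Representing $x$ by a point of $[0,1)$ and keeping only the last term in $\kappa$, we see that
\begin{equation}
\label{diagonal}
\iint_{|x-v|<1/L}\kappa(x,v)\,dx\,dv\geq(1-1/L)^2.
\end{equation}

Let $\eta:(0,1)\to[0,1]$ be smooth, compactly supported, and equal to one on $[1/L,1-1/L]$. For $1\leq i\leq k$ and $q\in\N$ define
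$$W(x,z):=1+\big(\kappa(qx,z_i)-1\big)\prod_{l\neq i}\eta(z_l).$$
The function $W$ is positive and has integral one in each of the variables $x$ and $z_i$. Let $\alpha:N\to N$ replace the coordinate $z_i$ by
$$\int_0^{z_i}W(x,z_1,\ldots,z_{i-1},v,z_{i+1},\ldots,z_k)\,dv,$$
and let $\beta:N\to N$ replace the coordinate $x$ by $\int_0^xW(s,z)\,ds$. Both maps are diffeomorphisms with Jacobian $W$, and both are the identity outside a compact set. Therefore
$$h_{i,L,q}:=\beta\circ\alpha^{-1}$$
has the first property in the lemma. It is of the form
\begin{equation}
\label{form}
h_{i,L,q}(x,y,z)=\big(x+\xi(x,z),\,y,\,\zeta(qx,z)\big).
\end{equation}
Here $|\xi|\leq1/q$, because $x\mapsto\int_0^xW(s,z)\,ds$ is increasing and fixes the multiples of $1/q$. The map $\zeta:\T\times Q\to Q$ depends on $i$ and $L$ but not on $q$. It changes only the $i$th coordinate of $z$, and $\partial\zeta_i/\partial z_i>0$.

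For $g\in L^1(Q)$ let $T_{i,L}g(z)=\int_\T g(\zeta(x,z))\,dx$, and let $E_ig\in L^1(Q)$ be the average of $g$ over the variable $z_i$. Both operators have norm at most one. For $T_{i,L}$ this is because $h_{i,L,1}$ preserves $dp$. We claim that for all $G\in L^1(dp)$ and $g\in L^1(Q)$,
\begin{equation}
\label{limits}
\lim_{q\to\infty}A(G\circ h_{i,L,q})=T_{i,L}AG\quad\text{and}\quad\lim_{L\to\infty}T_{i,L}g=E_ig\quad\text{in }L^1(Q).
\end{equation}
It is enough to check this when $G$ and $g$ are continuous with compact support. Substituting $x=(n+s)/q$ and using \eqref{form}, we have
$$A(G\circ h_{i,L,q})(z)=\int_0^1\int_\T\frac1q\sum_{n=0}^{q-1}G\left(\frac nq+O\Big(\frac1q\Big),y,\zeta(s,z)\right)dy\,ds.$$
These Riemann sums converge uniformly, which gives the first limit. For the second, fix the coordinates $z_l\in[1/L,1-1/L]$ with $l\neq i$. By the definition of $\alpha$, the map $(x,z_i)\mapsto(x,\zeta_i(x,z))$ sends Lebesgue measure to $\kappa(x,v)\,dx\,dv$. So \eqref{diagonal} shows that $\zeta_i(x,z)-x\to0$ in measure on $[0,1)\times Q$ as $L\to\infty$. The second limit now follows from the uniform continuity of $g$.

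Put $F_0=F$. For $i=1,\ldots,k$ in turn, \eqref{limits} allows us to choose $h_i=h_{i,L_i,q_i}$ so that $F_i:=F_{i-1}\circ h_i$ satisfies
$$\|AF_i-E_iAF_{i-1}\|_{L^1(Q)}<\epsilon/k.$$
At each stage $L_i$ can be taken as large as we wish. Let $h=h_1\circ\cdots\circ h_k$. Since $E_k\cdots E_1AF=\int F\,dp=0$, the map $h$ has the first and third properties.

For the second property, we show by induction that $\psi_i:=\phi\circ h_1\circ\cdots\circ h_i$ satisfies $\partial\psi_i>0$, provided that each $L_i$ was taken large enough. As $\phi$ depends only on $z$, \eqref{form} gives
$$\partial\psi_1=\big((\partial\phi)\circ h_1\big)\cdot(\partial\zeta_1)(q_1x,z)>0.$$
Let $i\geq2$. The function $\psi_{i-1}$ equals $\phi_0$ outside a compact set. We take $L_i$ so large that $\psi_{i-1}=\phi_0(z_1)$ whenever $z_1\notin[2/L_i,1-2/L_i]$. The map $h_i$ does not change $z_1$, so on this open set we also have $\psi_i=\phi_0(z_1)$. On the open set where $1/L_i<z_1<1-1/L_i$, the remaining coordinates of $h_i$ do not depend on $z_1$, and hence $\partial\psi_i=(\partial\psi_{i-1})\circ h_i>0$. These two open sets cover $N$, so the induction is complete.
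\end{proof}

We can now explain how the pieces fit together. Closeness of two vector fields controls their flows for a bounded time, but Lebesgue spectrum concerns all large times. Each of our approximating flows has a family of invariant tori, and it shears these tori past one another. By Lemma \ref{shear}, the shear takes care of all large times as long as we perturb along the tori. However, an ergodic limit cannot keep any of these families.

So we hand over from one family to the next. We first perturb along the old tori until the orbits on them are closed. Lemma \ref{regroup} regroups these closed orbits into new tori, which are also sheared. At this moment both families are invariant. We then perturb along the new tori, which gives up the old family while the new one keeps control of the spectrum. Consecutive families thus play the parts of the two parameters in \cite{Bak}.

Let $\C$ be the set of all slow vector fields of the form $X(H,\phi,\omega)$, where $(H,\phi)$ is admissible, $\phi$ depends only on $z$, and $\omega$ is irrational.\\

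\noindent\textbf{Initial step.}
The pair $(\mathrm{id},\phi_0)$ is admissible, and $X(\mathrm{id},\phi_0,\omega)=Y_\omega$. Our assumptions on $w$ imply that $\inf_{t>0}(w(t)-1)/t>0$. By Lemma \ref{model}, $Y_\omega$ is slow for all sufficiently small $\omega$. Taking $\omega$ to be irrational as well, we see that $\C$ is non-empty.\\

\noindent\textbf{Iterative step.}
Let $X\in\C$, $f\in L^2_0(\mu)$ and $\epsilon>0$. We will find $X'\in\C$ such that
\begin{equation}
\label{step}
\Delta(X,X')<\epsilon\quad\text{and}\quad\|P_{X'}f\|_2<\epsilon.
\end{equation}
Bounded functions are dense in $L^2_0(\mu)$ and $P_{X'}$ has norm one, so after approximating and rescaling we may assume that $|f|\leq1$.

Write $X=X(H,\phi,\omega)$ as in the definition of $\C$. By Lemma \ref{moving}, there is a non-zero real multiple $\omega_0$ of a primitive integer vector such that $X_0:=X(H,\phi,\omega_0)$ is slow and $\Delta(X,X_0)<\epsilon/2$. Using a matrix in $GL_2(\Z)$, we choose coordinates $(x,y)$ on $\T^2$ in which $\omega_0=(0,c)$ with $c\neq0$. This has no effect on $dp$, on $A$, or on which vectors are irrational.

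The function $F=\phi\cdot(f\circ H)$ belongs to $L^1(dp)$, and $\int F\,dp=\int f\,d\mu=0$. Let $h$ be given by Lemma \ref{regroup}, with
\begin{equation}
\label{small}
\|A(F\circ h)\|_{L^1(Q)}<\epsilon^2.
\end{equation}
Put $\psi=\phi\circ h$. This function does not depend on $y$, and the pair $(H\circ h,\psi)$ is admissible. Since $h$ commutes with translations in $y$, we have $h_*(\omega_0/\psi)=\omega_0/\phi$. So $X_0$ has a second description:
$$X_0=X(H\circ h,\psi,\omega_0).$$
We apply Lemma \ref{moving} again, this time to the pair $(H\circ h,\psi)$. It provides an irrational vector $\omega'=(\delta,c)$ such that
$$X':=X(H\circ h,\psi,\omega')$$
is slow and $\Delta(X_0,X')<\epsilon/2$. This gives the first inequality in \eqref{step}.

To see that $X'\in\C$ we must remove the dependence of $\psi$ on $x$. Let $\phi'=A\psi$, and define
$$\gamma(x,z):=\frac{1}{\delta\,\phi'(z)}\int_0^x\big(\psi(s,z)-\phi'(z)\big)\,ds,\qquad\Psi(p):=p+\gamma(x,z)\,\omega'.$$
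The function $\gamma$ is periodic in $x$ and has compact support in $N$. In coordinates,
$$\Psi(x,y,z)=\left(\frac{1}{\phi'(z)}\int_0^x\psi(s,z)\,ds,\ y+c\gamma(x,z),\ z\right).$$
So $\Psi$ is a diffeomorphism of $N$ with Jacobian $\psi/\phi'$, and
$$D\Psi\,\omega'=\left(1+\delta\frac{\partial\gamma}{\partial x}\right)\omega'=\frac{\psi}{\phi'}\,\omega'.$$
Thus $\Psi$ maps $\psi\,dp$ to $\phi'\,dp$ and $\omega'/\psi$ to $\omega'/\phi'$. Moreover $\partial\phi'=A(\partial\psi)>0$, and $\phi'=\phi_0$ outside a compact set. It follows that $(H\circ h\circ\Psi^{-1},\phi')$ is admissible and that
$$X'=X(H\circ h\circ\Psi^{-1},\phi',\omega')\in\C.$$

The map $\Psi$ preserves $z$. So by Lemma \ref{twist}, a function $g\in L^2(\mu)$ is invariant under the flow of $X'$ exactly when $g\circ H\circ h$ is a function of $z$. The projection $P_{X'}$ is the corresponding conditional expectation, that is,
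$$(P_{X'}f)\circ H\circ h=\frac{A\big(\psi\cdot(f\circ H\circ h)\big)}{A\psi}=\frac{A(F\circ h)}{A\psi}.$$
Since $|P_{X'}f|\leq1$, we deduce from \eqref{small} that
$$\|P_{X'}f\|_2^2\leq\int|P_{X'}f|\,d\mu=\|A(F\circ h)\|_{L^1(Q)}<\epsilon^2.$$
This proves \eqref{step}.\\

\noindent\textbf{Countable Lebesgue spectrum.}
We use Baire's theorem to carry out the iteration. Let $\overline\C$ be the closure of $\C$ in $(\V,\Delta)$. By Lemma \ref{complete} and the initial step, it is a non-empty complete metric space. Every $X\in\overline\C$ satisfies $\|D\Phi^X_t\|\leq w(|t|)$ for all $t$. By Lemma \ref{moving} and \eqref{convergence}, the measures $\sigma^X_{f,g}$ with $X\in\overline\C$ and $f,g\in L^2_0(\mu)$ are absolutely continuous on $\R\setminus\{0\}$.

For $i,n\in\N$ let
$$\mathcal E_{i,n}:=\{X\in\overline\C:\|P_Xf_i\|_2<1/n\}.$$
By \eqref{atom}, $\|P_Xf_i\|_2$ is an infimum of continuous functions of $X$, so this set is open. By \eqref{step} it is dense.

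Let $\mathcal L$ denote Lebesgue measure on $\R$. For $n\geq2$, let $\mathcal M_n$ be the set of $X\in\overline\C$ for which there are $g_1,\ldots,g_n\in L^2_0(\mu)$ with
\begin{equation}
\label{witness}
\sum_{i,l=1}^n\big|\sigma^X_{g_i,g_l}-\delta_{il}\mathcal L\big|(J_n)<2^{-n}.
\end{equation}
This set is open by \eqref{convergence}. If $X\in\C$, then Lemma \ref{twist} identifies an invariant subspace of $L^2_0(\mu)$ with $L^2(\R;\ell^2)$. Taking $g_i$ to be the indicator function of $J_n$ times the $i$th basis vector of $\ell^2$ makes the sum in \eqref{witness} vanish. So $\mathcal M_n$ contains $\C$ and is dense.

By Baire's theorem, the intersection of all the sets $\mathcal E_{i,n}$ and $\mathcal M_n$ is dense in $\overline\C$. Let $X$ belong to this intersection. Then $P_Xf_i=0$ for all $i$, so $P_X$ vanishes on $L^2_0(\mu)$. By \eqref{atom}, the spectral measures of $L^2_0(\mu)$ have no atom at zero. They are therefore absolutely continuous on all of $\R$.

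Let $\mathbf m$ be the multiplicity function of $L^2_0(\mu)$. Fix $n$ and take $g_1,\ldots,g_n$ as in \eqref{witness}. By Markov's inequality,
$$\sum_{i,l=1}^n\left|\frac{d\sigma^X_{g_i,g_l}}{d\lambda}(\lambda)-\delta_{il}\right|<1$$
for all $\lambda\in J_n$ outside a set of measure less than $2^{-n}$. For these $\lambda$ the matrix in \eqref{rank} is invertible. Hence
$$\mathcal L(\{\lambda\in J_n:\mathbf m(\lambda)<n\})<2^{-n}.$$
The sets $J_n$ increase to $\R\setminus\{0\}$, so $\mathbf m=\infty$ almost everywhere. The flow of $X$ has countable Lebesgue spectrum, and Theorem \ref{Main theorem} is proved.\qed

\begin{remark}
\label{sphere}
On $S^3\subset\mathbb C^2$ with its round volume, the flow in Theorem \ref{Main theorem} can be chosen without fixed points. Let $R_\theta(\xi_1,\xi_2)=(e(\theta_1)\xi_1,e(\theta_2)\xi_2)$ and $r=|\xi_1|^2$, so that $\mu=d\theta\,dr$ on $\{0<r<1\}$. Put
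$$\rho(r)=\tfrac23(2-r),\qquad z_1=\int_0^r\rho,\qquad\phi_0=1/\rho(r),\qquad Y_\omega=\rho(r)V_\omega.$$
The three properties in Lemma \ref{model} hold, the last because \eqref{Cj} is now valid on the whole sphere with a single constant. The rest of the proof uses nothing else about $M$. For a small irrational $\omega$, the vector field $Y_\omega$ belongs to $\C$ and has no zeros. The vector fields we constructed are dense in $\overline\C$, so some of them have no zeros either.
\end{remark}

\begin{remark}
\label{lower}
The function $w$ in Theorem \ref{Main theorem} cannot be allowed to grow arbitrarily slowly. Lower bounds of this kind are due to Fr\k{a}czek and Polterovich \cite{FP}, and in our setting the argument is short. Let $T\in\N$ and $\Gamma=\max_{0\leq t\leq T}\|D\Phi_t\|$. If the flow has countable Lebesgue spectrum, there is an $f$ for which the functions $f\circ\Phi_n$, $n\in\Z$, are orthonormal. Fix a Lipschitz function $g$ with $\|f-g\|_2<1/4$. We can partition $M$ into $O(\Gamma^d)$ sets on each of which $g\circ\Phi_1,\ldots,g\circ\Phi_T$ vary by at most $1/4$. So $T$ orthonormal vectors lie within distance $1/2$ of a subspace of dimension $O(\Gamma^d)$. By Bessel's inequality this dimension is at least $3T/4$, and therefore $\Gamma\geq cT^{1/d}$ for some $c>0$ independent of $T$. We do not know the optimal exponent between $1/d$ and $1$.
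\end{remark}

\end{document}
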